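\documentclass[12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,hyperref}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\from}{\colon}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dil}{dil}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\id}{id}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\title{Rectifiability and measure of fibers in the Heisenberg groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

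\begin{document}

\begin{abstract}
We prove that a regular fiber of a $C^1_{\mathrm H}$ map $\HH_n\to\R^k$ whose tangent groups are Heisenberg groups is covered, up to a null set, by bilipschitz images of subsets of its tangent group. For these tangent groups, which are generic in every even codimension $k<2n$, the notions of rectifiability of Franchi--Serapioni--Serra Cassano and of Pauls therefore coincide. No additional regularity is needed, and $k$ may exceed $n$. We deduce that every regular fiber with nonabelian tangent groups is locally Ahlfors regular and that its Hausdorff measure has a flat blow-up at every point.

Odd codimensions $k\le 2n-3$ behave differently. For generic tangent groups, we show that the fibers are bilipschitz rectifiable when the $\beta$--numbers of the map satisfy a Dini condition with exponent $\frac45$, and that this exponent is sharp.

The main difficulty is that a single fiber comes with no measure and no square function estimate. We construct a parameterization by Gray's flow, apply Dorronsoro's theorem in its domain, and use the resulting estimate to control the parameterization itself.
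\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Rectifiability of fibers}
A fiber of a Euclidean $C^1$ submersion is locally a bilipschitz image of its tangent plane. For this reason, Euclidean rectifiable sets can be defined either by equations or by parameterizations. In the Heisenberg group $\HH_n$, these two approaches give two definitions, and how they are related is a basic question of the subject.

The first is due to Franchi, Serapioni, and Serra Cassano \cite{FSSC01,FSSC07}, who developed it for $k\le n$. Its building blocks are the \emph{regular fibers} $S=f^{-1}(w)$, where $f$ is a $C^1_{\mathrm H}$ map from an open subset of $\HH_n$ to $\R^k$ with surjective horizontal differential $\nabla f$. The \emph{tangent group} of $S$ at $p$ is $T_pS=\ker\nabla f(p)\times\R$. It is isomorphic to $\HH_m\times\R^l$ for some $m,l$ with $2m+l=2n-k$, where $\HH_0$ denotes the center. For a generic kernel, $l=0$ if $k$ is even and $l=1$ if $k$ is odd.

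The second is due to Pauls \cite{Pauls}. Given a group $\WW$ of Hausdorff dimension $D$, a set is \emph{$\WW$--rectifiable} if countably many Lipschitz images of subsets of $\WW$ cover it up to an $\cH^D$--null set. It is \emph{bilipschitz $\WW$--rectifiable} if the maps can be taken bilipschitz.

Our main result is that the two definitions agree when the model is a Heisenberg group. Notation is collected in Section~\ref{sec:prel}.

\begin{thm}\label{thm:main}
Let $1\le m<n$ and $E\subset\HH_n$. The following are equivalent.
\begin{enumerate}
\item $E$ is bilipschitz $\HH_m$--rectifiable.
\item $E$ is $\HH_m$--rectifiable.
\item Up to an $\cH^{2m+2}$--null set, $E$ is covered by countably many regular fibers whose tangent groups are isomorphic to $\HH_m$.
\item Up to an $\cH^{2m+2}$--null set, $E$ is covered by countably many sets that are tangent, at each of their points, to a vertical subgroup isomorphic to $\HH_m$.
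\end{enumerate}
\end{thm}

For instance, (4) holds for the part of any fiber of any Lipschitz map $\HH_n\to\R^{2n-2m}$ on which the Pansu differential exists and has kernel isomorphic to $\HH_m$.

Earlier parameterizations of regular fibers require more than $C^1_{\mathrm H}$ regularity. Cole and Pauls \cite{CP} and Bigolin and Vittone \cite{BV} treated Euclidean $C^1$ surfaces in $\HH_1$. Antonelli and Le Donne \cite{AL}, building on \cite{LDY}, treated smooth hypersurfaces in $\HH_n$, $n\ge2$; they also showed that the two definitions differ in some other Carnot groups. Di Donato, F\"assler, and Orponen \cite{DFO} treated hypersurfaces with H\"older continuous normal. See \cite{Orponen} for the converse problem in $\HH_1$.

When $k>n$, even the measure of a fiber is in question. Kozhevnikov \cite{Koz} found regular fibers of codimension $2n$ with zero or infinite $\cH^2$ measure, and Antonelli and Young \cite{AYv} found curves that satisfy a cone condition around the center and have dimension greater than $2$. In their proof of the coarea formula for maps $\HH_n\to\R^{2n}$ \cite{AY}, which is the starting point of this paper, Antonelli and Young identify the absence of a rectifiability theory for fibers as the main obstacle, and they point out that it persists for $n<k<2n$.

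We show that these phenomena disappear when the cone is centered on $\HH_m$ with $m\ge1$. Let $\nu\from\HH_n\to\R^{2n-2m}$ list the last $2n-2m$ horizontal coordinates, so that $\ker\nu=\HH_m$. For $g\from\HH_n\to\R^{2n-2m}$, let
\[
\Gamma_g=\{p\in\HH_n:\nu(p)=g(p)\}.
\]
By McShane's extension theorem, any set satisfying the cone condition $|\nu(p)-\nu(q)|\le\epsilon d(p,q)$ lies in some $\Gamma_g$ with $\Lip g\le\sqrt{2n}\,\epsilon$.

\begin{thm}\label{thm:cone}
Let $1\le m<n$. There are $\epsilon_0,C>0$, depending only on $n$, such that if $\Lip g\le\epsilon\le\epsilon_0$, then for all $p\in\Gamma_g$ and $R>0$,
\[
C^{-1}R^{2m+2}\le\cH^{2m+2}(\Gamma_g\cap B_R(p))\le CR^{2m+2}.
\]
Outside a set of measure at most $C\epsilon R^{2m+2}$, the set $\Gamma_g\cap B_R(p)$ is a $(1+C\epsilon^{1/4})$--bilipschitz image of a subset of $\HH_m$. Moreover, $\Gamma_g$ is bilipschitz $\HH_m$--rectifiable.
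\end{thm}

As in \cite{AY}, the analytic input is the F\"assler--Orponen version of Dorronsoro's theorem \cite{FO}. There it is applied on $\HH_n$ and gives information on almost every fiber. To reach every fiber, we apply it on $\HH_m$, through the parameterization that we are trying to construct. The argument has four steps.
\begin{enumerate}
\item A sequence of smooth approximations of $g$ gives a family of smooth contact manifolds that starts at $\HH_m$ and converges to $\Gamma_g$. The flow in Gray's stability theorem \cite{Gray} parameterizes them by contact maps $F_r$, and its trajectories are horizontal (Section~\ref{sec:gray}).
\item We stop the flow at the scale where the derivative of $F_r$ moves away from the identity. The measure of the stopped region is bounded by a square function of the velocity (Section~\ref{sec:stop}).
\item We choose each approximation of $g$ by least squares on the preceding manifold. The stopped flow is a Lipschitz map $\tilde F$, so Dorronsoro's theorem applies to $g\circ\tilde F$. Because the trajectories are horizontal, this bounds the square function by a small constant plus a small multiple of itself (Section~\ref{sec:proof}).
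\item The stopped region is thus small, and we restart the construction inside it (Section~\ref{sec:reduction}).
\end{enumerate}
The use of local affine approximations follows Reifenberg-type constructions such as \cite{Toro,DT}, and the stopping time is of the kind used in \cite{DS}.

\subsection{The measure of fibers}
Theorem~\ref{thm:cone} also controls fibers whose tangent groups are not Heisenberg groups, because they can be sliced by fibers whose tangent groups are.

\begin{thm}\label{thm:measure}
Equip $\HH_n$ with any left-invariant homogeneous distance. Let $S$ be a regular fiber of codimension $k$, let $D=2n+2-k$, and suppose that $T_pS$ is nonabelian. Then $\cH^D(S\cap B_r(q))$ is comparable to $r^D$ for all $q\in S$ near $p$ and all small $r$, and
\[
\cH^D\res\dil_{1/r}(p^{-1}S)\longrightarrow\cH^D\res T_pS\qquad\text{weakly as }r\to0.
\]
\end{thm}

For $k\le n$, regular fibers are locally intrinsic graphs and their measure is well understood \cite{FSSC07,JNGV}. For $k>n$, Ahlfors regularity was known under additional regularity of the map \cite{Koz}. In that range the hypothesis of Theorem~\ref{thm:measure} is optimal. Indeed, let $\gamma\subset\HH_1$ be one of Kozhevnikov's fibers whose measure is not locally finite, and let $l=2n-k<n$. Then $\gamma\times\R^l\subset\HH_1\times\R^l\subset\HH_n$ is a regular fiber of codimension $k$ with abelian tangent groups, and by Eilenberg's inequality its measure is not locally finite.

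\subsection{The exponent \texorpdfstring{$\frac45$}{4/5}}
When the tangent group has a Euclidean factor, parameterizations need more regularity. In the generic case we find the exact exponent. For $f\from\HH_n\to\R^k$, let
\[
\beta^\infty_f(r)=\sup_{p\in\HH_n}\ \inf_{A\text{ affine}}\ r^{-1}\|f-A\|_{L_\infty(B_r(p))}.
\]

\begin{thm}\label{thm:dini}
Let $1\le m<n$ and $k=2(n-m)-1$. Let $f\from\HH_n\to\R^k$ be a $C^1_{\mathrm H}$ map such that
\begin{equation}\label{eq:dini}
\int_0^1\beta^\infty_f(r)^{4/5}\,\frac{\mathrm dr}{r}<\infty.
\end{equation}
For every $w\in\R^k$, the set $S$ of points $p\in f^{-1}(w)$ at which $\ker\nabla f(p)\times\R$ is isomorphic to $\HH_m\times\R$ is bilipschitz $(\HH_m\times\R)$--rectifiable.
\end{thm}

\begin{thm}\label{thm:sharp}
Let $m,l\ge1$ with $m+l\le n$, let $\WW=\HH_m\times\R^l$, and let $k=2n-2m-l$. There is a $C^1$ map $f\from\HH_n\to\R^k$ with $\beta_f^\infty(r)\lesssim(\log\frac2r)^{-5/4}$ for $r\le1$ such that every fiber of $f$ is regular, has all its tangent groups isomorphic to $\WW$, and meets every Lipschitz image of a subset of $\WW$ in an $\cH^{2n+2-k}$--null set.
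\end{thm}

Thus $\frac45$ cannot be replaced by any larger number in \eqref{eq:dini}. For comparison, the corresponding Euclidean exponent is $2$ \cite{Toro}, while \cite{DFO} deals with $k=1$ and power decay. As a concrete example, for $\alpha>1$ the $C^1$ hypersurface
\[
\Big\{y_2=\sum_{j\ge1}j^{-\alpha}10^{-j}\sin(10^jx_1)\Big\}\subset\HH_2
\]
is $(\HH_1\times\R)$--rectifiable if and only if $\alpha>\frac54$. Theorems~\ref{thm:main} and~\ref{thm:sharp} also show that, for a nonabelian proper vertical subgroup $\WW$, all regular fibers with tangent groups isomorphic to $\WW$ are $\WW$--rectifiable if and only if $\WW$ is a Heisenberg group.

We prove Theorem~\ref{thm:dini} in Section~\ref{sec:odd} and Theorem~\ref{thm:sharp} in Appendix~\ref{app}. We do not determine the exponent for $l\ge2$, and we do not parameterize fibers with abelian tangent groups, such as surfaces in $\HH_1$.

\section{Preliminaries}\label{sec:prel}

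\subsection{The Heisenberg groups and general notation}
Let $\omega=\sum_i\mathrm dx_i\wedge\mathrm dy_i$ on $\R^{2n}$, with coordinates $(x_1,y_1,\dots,x_n,y_n)$. We write $\HH_n=\R^{2n}\times\R$, with product
\[
(v,z)(v',z')=(v+v',z+z'+\tfrac12\omega(v,v')),
\]
projection $\pi(v,z)=v$, and dilations $\dil_r(v,z)=(rv,r^2z)$. The left-invariant fields $X_e=\partial_e+\frac12\omega(v,e)\partial_z$, $e\in\R^{2n}$, span the kernel of $\theta=\mathrm dz-\frac12\omega(v,\mathrm dv)$, and $\mathrm d\theta=-\omega$. We put $Z=\partial_z$. For a vector-valued function $\varphi$, we write $\nabla\varphi$ for the linear map $e\mapsto X_e\varphi$ and $\nabla^l\varphi$ for its iterates, measured in Hilbert--Schmidt norm. A continuous $\varphi$ is $C^1_{\mathrm H}$ if $\nabla\varphi$ exists and is continuous.

Unless stated otherwise, $d$ is the Carnot--Carath\'eodory distance. Open balls are denoted by $B_r(p)$, and $B_r=B_r(0)$. Lebesgue measure is $|\cdot|$, Hausdorff measures are defined with the gauge $(\diam)^D$, and $r_j=2^{-j}$. Constants in $\lesssim$ and $\approx$ depend only on $n$ and on the number of derivatives involved. The group law gives, for $0<\eta\le1$ and $p,q$ at distance $\lesssim R$ from $0$,
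\begin{equation}\label{eq:close}
|\pi(p)-\pi(q)|\lesssim\eta R,\quad|z(p)-z(q)|\lesssim\eta R^2\quad\Longrightarrow\quad d(p,q)\lesssim\sqrt\eta\,R.
\end{equation}

For $1\le m\le n$ we split $\pi=(u,\nu)\in\R^{2m}\times\R^{2n-2m}$ and set
\[
G=\HH_m=\ker\nu,\qquad Q=2m+2.
\]
The inclusion $G\subset\HH_n$ is isometric. Greek letters $\xi,\zeta$ denote points of $G$, and balls around them are taken in $G$. A smooth map $F\from G\to\HH_n$ is \emph{contact} if it sends horizontal vectors to horizontal vectors. In that case
\begin{equation}\label{eq:chain}
\nabla(\varphi\circ F)=(\nabla\varphi\circ F)\,\nabla(\pi\circ F).
\end{equation}

\subsection{Vertical subgroups and Lipschitz maps}
A \emph{vertical subgroup} is a set $W\times\R$, where $W\subset\R^{2n}$ is a subspace. If $\omega|_W$ has rank $2m$ and $\dim W=2m+l$, a linear symplectic map takes $W$ to the coordinate subspace with coordinates $x_1,y_1,\dots,x_m,y_m,x_{m+1},\dots,x_{m+l}$. Linear symplectic maps act on $\HH_n$ by bilipschitz automorphisms. A set $E$ is \emph{tangent} to $W\times\R$ at $p$ if $\dist(\pi(q)-\pi(p),W)=o(d(p,q))$ as $q\to p$ in $E$. A regular fiber is tangent to its tangent groups.

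Left translations and dilations preserve the class of sets $\Gamma_g$ with $\Lip g\le\epsilon$.

\begin{lemma}\label{lem:dist}
If $\Lip g\le\frac12$, then $\dist(p,\Gamma_g)\le2|\nu(p)-g(p)|$ for all $p\in\HH_n$.
\end{lemma}
\begin{proof}
Let $f=\nu-g$, $p_0=p$, and $p_{i+1}=p_i\cdot((0,-f(p_i)),0)$. Then $d(p_i,p_{i+1})=|f(p_i)|$ and $|f(p_{i+1})|=|g(p_i)-g(p_{i+1})|\le\frac12|f(p_i)|$. So the $p_i$ converge to a point of $\Gamma_g$ within $2|f(p)|$ of $p$.
\end{proof}

The next statement combines Pansu's differentiability theorem and the area formula, in the form given in \cite{Mag01}, with the theorems of Lusin and Egorov.

\begin{thm}[\cite{Pansu,Mag01}]\label{thm:pansu}
Let $\WW$ be a Carnot group of Hausdorff dimension $D$, let $E\subset\WW$ be closed, and let $F\from E\to\HH_n$ be Lipschitz. There are countably many compact sets $K_i\subset E$ with $\cH^D(F(E\setminus\bigcup K_i))=0$ such that on each $K_i$ the Pansu differential $DF_\xi$ is injective and continuous in $\xi$, and
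\[
d\big(F(\xi)^{-1}F(\zeta),DF_\xi(\xi^{-1}\zeta)\big)=o(d(\xi,\zeta))\quad\text{uniformly for }\xi,\zeta\in K_i.
\]
\end{thm}

Since Lipschitz maps extend to the closure of their domain, assuming that $E$ is closed costs nothing.

\subsection{Affine approximations}
A map on a Heisenberg group is \emph{affine} if it is an affine function of the horizontal coordinates. Let $\|\cdot\|_B$ be the $L_2$ norm for the normalized Lebesgue measure on a ball $B$, and let
\[
\beta_\varphi(\xi,r)=\inf_{A\text{ affine}}r^{-1}\|\varphi-A\|_{B_r(\xi)}.
\]
By scaling and finite dimensionality, every affine $A$ satisfies
\begin{equation}\label{eq:norms}
\|A\|_{B_r(\xi)}\approx\|A\|_{L_\infty(B_r(\xi))}\approx|A(\xi)|+r\Lip A.
\end{equation}
In particular, $\beta_\varphi\lesssim\Lip\varphi$, and the best $L_2$ affine approximation of $\varphi$ on a ball has Lipschitz constant $\lesssim\Lip\varphi$.

\begin{thm}[{\cite[Theorem 6.1]{FO}}]\label{thm:dor}
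If $\varphi$ is a compactly supported Lipschitz map from $G=\HH_m$, $m\ge1$, to a Euclidean space, then
\[
\int_G\int_0^\infty\beta_\varphi(\xi,r)^2\,\frac{\mathrm dr}r\ud\xi\lesssim\int_G|\nabla\varphi|^2.
\]
\end{thm}

For each $j\ge0$ we fix a maximal $r_j$--separated set $\cN_j\subset\HH_n$ and a smooth partition of unity $\{\chi_{j,p}\}_{p\in\cN_j}$, with $\chi_{j,p}$ supported in $B_{2r_j}(p)$ and $|\nabla^l\chi_{j,p}|\lesssim r_j^{-l}$. The supports have bounded overlap.

\section{Reduction to a single parameterization}\label{sec:reduction}

In this section we deduce Theorems~\ref{thm:main}--\ref{thm:measure} from the following proposition, which is proved in Section~\ref{sec:proof}.

\begin{prop}\label{prop:key}
Let $1\le m<n$ and let $\epsilon>0$ be sufficiently small. Suppose that $\Lip g\le\epsilon$ and that $g$ vanishes outside $B_1$. There are a continuous surjection $F\from G\to\Gamma_g$ and a $1$--Lipschitz function $h\from G\to[0,1]$ such that $|\{h>0\}|\lesssim\epsilon$ and, for all $\xi,\zeta\in G$, we have $d(F(\xi),\xi)\lesssim\epsilon$ and
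\begin{equation}\label{eq:key}
d\big(F(\xi)^{-1}F(\zeta),\xi^{-1}\zeta\big)\lesssim\epsilon^{1/4}\max\{d(\xi,\zeta),h(\xi)\}.
\end{equation}
\end{prop}

\subsection{Proofs of Theorems~\ref{thm:cone} and \ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
Translate and dilate so that $p=0$ and $R=\frac12$; then $g(0)=0$. Multiplying $g$ by a $2$--Lipschitz cutoff gives a $3\epsilon$--Lipschitz map that equals $g$ on $B_{1/2}$ and vanishes outside $B_1$. Let $F,h$ be given by Proposition~\ref{prop:key} for this map, and let
\[
K=\{h=0\}\cap F^{-1}(B_{1/2}).
\]
Then $F(K)\subset\Gamma_g\cap B_{1/2}$, and $K$ differs from $G\cap B_{1/2}$ by a set of measure $\lesssim\epsilon$. By \eqref{eq:key}, $F|_K$ is $(1+C\epsilon^{1/4})$--bilipschitz. This gives the lower bound on the measure.

If $h(\xi)>0$, then $B_{h(\xi)}(\xi)\subset\{h>0\}$. Choose disjoint balls $B_{h(\xi_i)}(\xi_i)$ whose fivefold enlargements cover $\{h>0\}$. Then $\sum h(\xi_i)^Q\lesssim\epsilon$, and by \eqref{eq:key} the image of the $i$th enlarged ball has diameter $\lesssim h(\xi_i)$. These images cover $(\Gamma_g\cap B_{1/2})\setminus F(K)$.

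Undoing the normalization, we have covered an arbitrary set $\Gamma_g\cap B_R(p)$ by one bilipschitz image, of measure $\lesssim R^Q$, and by balls centered on $\Gamma_g$ whose radii satisfy $\sum R_i^Q\le C\epsilon R^Q$. Suppose that $C\epsilon\le\frac12$ and repeat this in each ball. After $N$ steps the remaining balls satisfy $\sum R_i^Q\le(C\epsilon)^NR^Q$, so the points that lie in none of the bilipschitz images form an $\cH^Q$--null set. The images obtained after the first step have total measure $\lesssim\sum_{N\ge1}(C\epsilon)^NR^Q\lesssim\epsilon R^Q$. The theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The implications (1)$\Rightarrow$(2) and (3)$\Rightarrow$(4) are immediate.

For (2)$\Rightarrow$(3), it suffices to consider $F(K)$, where $K\subset\HH_m$ is one of the compact sets in Theorem~\ref{thm:pansu}. The image of $DF_\xi$ is $W_\xi\times\R$, with $W_\xi$ symplectic of dimension $2m$. After subdividing $K$, we may assume that $F|_K$ is bilipschitz and that $W_\xi=\ker L_\xi$ for a continuous family of linear surjections $L_\xi\from\R^{2n}\to\R^{2n-2m}$. Then
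\[
|L_\xi(\pi F(\zeta)-\pi F(\xi))|=o\big(d(F(\xi),F(\zeta))\big)
\]
uniformly on $K$. This is the hypothesis of the Whitney extension theorem \cite[Theorem 6.8]{FSSC01}, which gives a $C^1_{\mathrm H}$ map $f$ with $f(F(\xi))=0$ and $\nabla f(F(\xi))=L_\xi$ for $\xi\in K$. On a neighborhood of $F(K)$, $\nabla f$ is surjective with symplectic kernel.

For (4)$\Rightarrow$(1), suppose that $E$ is tangent at each $p\in E$ to some $W_p\times\R\cong\HH_m$. Fix a countable dense set of linear symplectic maps and let $\epsilon=\epsilon_0/\sqrt{2n}$. For each $p\in E$, choose $T$ in this set with $TW_p$ very close to $\R^{2m}$. Then there is an integer $N$ such that
\[
|\nu(Tp)-\nu(Tq)|\le\epsilon\,d(Tp,Tq)\qquad\text{for all }q\in E\cap B_{1/N}(p).
\]
Split the points with a given pair $(T,N)$ into countably many sets $E'$ of diameter less than $1/N$. Each $TE'$ lies in some $\Gamma_g$ with $\Lip g\le\epsilon_0$, so Theorem~\ref{thm:cone} applies.
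\end{proof}

\subsection{Proof of Theorem~\ref{thm:measure}}
In this subsection, Hausdorff measures and diameters refer to an arbitrary left-invariant homogeneous distance $d'$, and constants may depend on $d'$.

\begin{lemma}\label{lem:weak}
If $\Lip g_i\to0$ and $g_i(0)\to0$, then $\cH^Q\res\Gamma_{g_i}\to\cH^Q\res G$ weakly.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:dist}, there are $p_i\in\Gamma_{g_i}$ with $p_i\to0$. Fix $R$. The proof of Theorem~\ref{thm:cone} gives maps $F_i\from K_i\to\Gamma_{g_i}\cap B_R(p_i)$ whose images omit a set of measure $o(1)$, such that $|K_i\triangle(G\cap B_R)|\to0$ and $d(F_i(\xi),p_i\xi)\to0$ uniformly. Since $d'$ is comparable to $d$, \eqref{eq:key} shows that the bilipschitz constants of the $F_i$ with respect to $d'$ tend to $1$. Hence the integrals of any continuous function compactly supported in $B_R$ converge.
\end{proof}

We now slice $S$. (Slicing by Heisenberg subgroups is also used in \cite{CLY}, for intrinsic graphs of codimension one.) Let $T_pS=W\times\R$. Since this group is nonabelian, $W$ contains a symplectic plane. After a translation and an automorphism, which only changes $d'$, we may assume that $p=0$ and $W=\R^2\oplus V$ with $V\subset\R^{2n-2}$. We take $m=1$, so that $D=4+\dim V$. Let $V^\perp$ be the orthogonal complement of $V$ in $\R^{2n-2}$. For $g\from\HH_n\to V^\perp$ with small Lipschitz constant, put
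\[
S_g=\bigcup_{c\in V}\Gamma_{c+g},\qquad\mu_g=\int_V\cH^4\res\Gamma_{c+g}\ud c;
\]
see \cite[2.10.26]{Fed} for measurability. We may assume that $S=f^{-1}(0)$, where $f$ takes values in $V^\perp$ and $\nabla f(0)$ is the orthogonal projection $P$ onto $V^\perp$. Extending $(P\circ\pi-f)|_{B_\rho}$, we see that $S\cap B_\rho=S_g\cap B_\rho$, where $g(0)=0$ and $\Lip g\to0$ as $\rho\to0$.

Let $q\in\Gamma_{c_0+g}$. The slice $\Gamma_{c+g}$ misses $B_r(q)$ if $|c-c_0|\ge r$, and by Lemma~\ref{lem:dist} it meets $B_{r/2}(q)$ if $|c-c_0|<r/4$. Theorem~\ref{thm:cone} therefore gives $\mu_g(B_r(q))\approx r^D$. It follows that $\mu_g\approx\cH^D\res S_g$, which proves the first assertion.

By Lemma~\ref{lem:weak} and dominated convergence,
\begin{equation}\label{eq:mu}
\mu_{g_i}\to\mu_0\text{ weakly}\qquad\text{whenever }g_i(0)=0\text{ and }\Lip g_i\to0,
\end{equation}
and $\mu_0$ is a Haar measure on $T_pS$. To pass to Hausdorff measures, let
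\[
\kappa=\sup_{\diam E\le1}\mu_0(E),\qquad
\Theta_g(q)=\lim_{t\to0}\ \sup_{q\in E,\ 0<\diam E<t}\frac{\mu_g(E)}{(\diam E)^D},
\]
where $E$ ranges over closed sets. We claim that $\sup_{S_g}|\Theta_g-\kappa|\to0$ as $\Lip g\to0$. The class of measures $\mu_g$ is invariant under translation and rescaling, so it suffices to test sets of unit size that contain $q=0$. If $0\in E_i$ and $\diam E_i=1$, then a subsequence converges in the Hausdorff metric to a set $E$, and \eqref{eq:mu} gives $\limsup\mu_{g_i}(E_i)\le\mu_0(E)\le\kappa$ along it. Conversely, take $E\ni0$ with $\diam E\le1$ and $\mu_0(E)>\kappa-\eta$. Its closed $\eta$--neighborhood has diameter at most $1+2\eta$ and $\mu_{g_i}$--measure at least $\kappa-\eta$ for large $i$. This proves the claim.

By Federer's density theorems \cite[2.10.17--18]{Fed}, in the form of \cite{Mag15}, bounds $a\le\Theta_g\le b$ on $S_g$ imply $a\,\cH^D\res S_g\le\mu_g\le b\,\cH^D\res S_g$. So \eqref{eq:mu} gives $\cH^D\res S_{g_i}\to\kappa^{-1}\mu_0=\cH^D\res T_pS$. Finally, on $B_{1/\sqrt r}$ the set $\dil_{1/r}S$ agrees with some $S_g$ with $g(0)=0$ and $\Lip g=o(1)$ as $r\to0$. This proves Theorem~\ref{thm:measure}.\qed

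\section{Deformations through contact maps}

Let $1\le m\le n$, and let $I\from\R^{2m}\to\R^{2n}$ be the inclusion.

\begin{defn}\label{def:deformation}
An \emph{$\epsilon$--deformation} is a family of contact maps $F_r\from G\to\HH_n$, $0<r\le1$, smooth in $(r,\xi)$ on each $[r_{j+1},r_j]\times G$, together with smooth maps $v_r\from\HH_n\to\R^{2n}$, such that:
\begin{enumerate}
\item $F_1$ is the inclusion, and $F_r=F_1$ outside a fixed bounded set;
\item $d(F_r(\xi),F_s(\xi))\le\epsilon r$ for $s\le r$;
\item for $r\notin\{r_j\}$, we have $\partial_r(\pi\circ F_r)=v_r\circ F_r$ and
\[
a(\xi,r):=\sum_{l=0}^2r^l\,|\nabla^lv_r|(F_r(\xi))\le\epsilon.
\]
\end{enumerate}
We put $F_0=\lim_{r\to0}F_r$, $F_r=F_1$ for $r>1$, and $M_r=\nabla(\pi\circ F_r)$.
\end{defn}

\subsection{Gray's flow}\label{sec:gray}

\begin{lemma}\label{lem:gray}
Let $m<n$ and let $\epsilon$ be small. Let $g_j\from\HH_n\to\R^{2n-2m}$, $j\ge0$, be smooth maps that vanish outside $B_8$, with $g_0=0$ and
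\[
|g_{j+1}-g_j|\le\epsilon r_j,\qquad|\nabla^lg_j|\le\epsilon r_j^{1-l}\quad(l=1,2,3).
\]
Let $g=\lim g_j$. There is a $C\epsilon$--deformation with $F_0(G)=\Gamma_g$ and $a=0$ outside $B_8$, such that
\begin{align}
d(F_r(\xi),F_s(\xi))&\le\int_s^ra(\xi,t)\ud t&&(s\le r\le1),\label{eq:horizontal}\\
a(\xi,r)&\lesssim\sum_{l=0}^2r^{l-1}|\nabla^l(g_{j+1}-g_j)|(F_r(\xi))&&(r_{j+1}<r<r_j).\label{eq:abound}
\end{align}
The construction of $F_r$ for $r\ge r_j$ uses only $g_0,\dots,g_j$.
\end{lemma}

\begin{proof}
Let $g^r$ be affine in $r$ on each $[r_{j+1},r_j]$, with $g^{r_j}=g_j$, and let $f^r=\nu-g^r$. The space $W_r(x)=\ker\nabla f^r(x)$ is close to $\R^{2m}$, hence symplectic. So $\nabla f^r(x)$ is invertible on the symplectic complement $W_r(x)^\omega$. Its inverse has the form $P(\nabla g^r(x))$, where $P$ is a fixed smooth function defined near the zero matrix. Put
\[
v_r=P(\nabla g^r)\,\partial_rg^r\in W_r^\omega .
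\]
Let $\Phi_r$ be the flow of the compactly supported horizontal field $V_r=X_{v_r}$, with $\Phi_1=\id$, and let $F_r=\Phi_r|_G$. Horizontality gives \eqref{eq:horizontal}, and the Leibniz rule gives \eqref{eq:abound}. In particular, $a\lesssim\epsilon$.

Since $\partial_rf^r+\nabla f^r\,v_r=0$, we have $f^r\circ\Phi_r=\nu$. Thus $F_r$ is a diffeomorphism onto $\Gamma_{g^r}$. The horizontal vectors tangent to this $(2m+1)$--manifold are the $X_e$ with $e\in W_r$. They form a hyperplane field on which $\iota_{V_r}\mathrm d\theta$ vanishes, so $\iota_{V_r}\mathrm d\theta=\lambda_r\theta$ on $T\Gamma_{g^r}$ for a smooth function $\lambda_r$. As $\theta(V_r)=0$, Cartan's formula gives
\[
\partial_rF_r^*\theta=F_r^*(\iota_{V_r}\mathrm d\theta)=(\lambda_r\circ F_r)\,F_r^*\theta.
\]
Hence $F_r^*\theta$ is a multiple of $\theta|_G$, that is, $F_r$ is contact.

The maps $F_r$ and $g^r$ converge uniformly as $r\to0$, so $F_0(G)\subset\Gamma_g$. If $p\in\Gamma_g$, then $\dist(p,F_r(G))\to0$ by Lemma~\ref{lem:dist}. Since $F_0$ is proper, its image is closed and contains $p$.
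\end{proof}

\subsection{The stopping scale}\label{sec:stop}
Given an $\epsilon$--deformation and $\delta>0$, call $(\zeta,r)\in G\times(0,1]$ \emph{bad} if $|M_r(\zeta)-I|\ge\delta$. Let
\begin{equation}\label{eq:h}
h(\xi)=\sup\big(\{0\}\cup\{r-d(\xi,\zeta):(\zeta,r)\text{ is bad}\}\big).
\end{equation}
This is a compactly supported $1$--Lipschitz function with values in $[0,1]$. For $0<\tau<\frac12$, put $h_\tau=\max\{h,\tau\}$ and
\[
\Omega_\tau=\{(\xi,r):h_\tau(\xi)<r<1\},\qquad\cA_\tau=\iint_{\Omega_\tau}a(\xi,r)^2\,\frac{\mathrm dr}r\ud\xi.
\]

\begin{prop}\label{prop:stop}
There is a $c_0>0$ such that the following holds if $\delta\le c_0$ and $\epsilon\le c_0\delta$. If $0<r\le1$ and $r\ge h(\xi)/2$, then
\begin{equation}\label{eq:M}
|M_r(\xi)-I|\le2\delta,\qquad r|\nabla M_r(\xi)|\lesssim\int_r^1\Big(\frac rs\Big)^{1/2}a(\xi,s)\,\frac{\mathrm ds}s\lesssim\epsilon.
\end{equation}
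For all $\xi,\zeta\in G$ and $r\ge0$,
\begin{equation}\label{eq:straight}
d\big(F_r(\xi)^{-1}F_r(\zeta),\xi^{-1}\zeta\big)\lesssim\sqrt\delta\,\max\{d(\xi,\zeta),h(\xi),r\}.
\end{equation}
Finally,
\begin{equation}\label{eq:stop}
|\{h>\tau\}|\lesssim\delta^{-2}\cA_\tau.
\end{equation}
\end{prop}

\begin{proof}
Let $w_r=v_r\circ F_r$. By \eqref{eq:chain},
\begin{equation}\label{eq:ode}
\begin{aligned}
\partial_rM_r&=\nabla w_r=(\nabla v_r\circ F_r)M_r,\\
\partial_r\nabla M_r&=(\nabla v_r\circ F_r)\nabla M_r+(\nabla^2v_r\circ F_r)(M_r,M_r).
\end{aligned}
\end{equation}
A pair $(\xi,r)$ with $r>h(\xi)$ is not bad. By the first equation, $M_r(\xi)$ changes by $O(\epsilon)$ as $r$ goes from $h(\xi)$ to $h(\xi)/2$. This proves the first bound in \eqref{eq:M}. In the same range, the second equation gives $|\partial_r\nabla M_r|\le\epsilon r^{-1}|\nabla M_r|+Cr^{-2}a$. Since $\nabla M_1=0$, Gronwall's inequality gives the rest of \eqref{eq:M}.

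Let $R$ be the maximum in \eqref{eq:straight}; we may assume that $R>0$. On a geodesic $\gamma$ from $\xi$ to $\zeta$ we have $h\le2R$, so $|M_R-I|\le2\delta$. The horizontal curves $\xi^{-1}\gamma$ and $F_R(\xi)^{-1}F_R(\gamma)$ start at $0$, and the velocities of their projections differ by at most $2\delta$. Their endpoints therefore differ by $O(\delta R)$ in $\pi$ and by $O(\delta R^2)$ in $z$. Replacing $F_R$ by $F_r$ multiplies $F_R(\xi)^{-1}F_R(\zeta)$ on each side by an element within $\epsilon R$ of $0$, which preserves these bounds. Now \eqref{eq:straight} follows from \eqref{eq:close}.

To prove \eqref{eq:stop}, we estimate $N(\xi)=M_{h_\tau(\xi)}(\xi)-I$ from both sides. Suppose that $h(\xi)>\tau$. By compactness, the supremum in \eqref{eq:h} is attained at a bad pair $(\zeta,r)$. Then $r>\tau$ and $\xi\in B_r(\zeta)$, and $h(\zeta)=r$ because $r\le h(\zeta)\le h(\xi)+d(\xi,\zeta)=r$. On $B_{r/2}(\zeta)$ we thus have $\frac r2\le h_\tau\le\frac{3r}2$. By \eqref{eq:M} and \eqref{eq:ode}, on this ball
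\[
|N|\ge|M_r(\zeta)-I|-C\epsilon\ge\delta/2.
\]
The Vitali covering lemma, applied to the balls $B_r(\zeta)$, gives
\begin{equation}\label{eq:Nlower}
\delta^2|\{h>\tau\}|\lesssim\int_G|N|^2.
\end{equation}

For the upper bound, consider the horizontal vector field on $G$ with components
\[
U(\xi)=\int_{h_\tau(\xi)}^1(M_r(\xi)-I)^{\mathsf T}w_r(\xi)\ud r.
\]
It is Lipschitz and compactly supported, so its horizontal divergence has integral zero. Since $\langle M_r-I,\nabla w_r\rangle=\frac12\partial_r|M_r-I|^2$, we have almost everywhere
\[
\dv U=-\tfrac12|N|^2+\int_{h_\tau}^1\langle\dv M_r,w_r\rangle\ud r-\langle N\nabla h_\tau,w_{h_\tau}\rangle.
\]
(The jumps of $w_r$ at $r=r_j$ play no role, because $\nabla h_\tau=0$ almost everywhere on each level set of $h_\tau$.) The last term is at most $2\delta\epsilon\one_{\{h>\tau\}}$ in absolute value. By \eqref{eq:M}, the middle term is bounded by a constant times
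\[
\iint_{h_\tau<r<s<1}\Big(\frac rs\Big)^{1/2}a(\xi,r)a(\xi,s)\,\frac{\mathrm ds}s\frac{\mathrm dr}r\le2\int_{h_\tau}^1a(\xi,r)^2\,\frac{\mathrm dr}r.
\]
Therefore $\int|N|^2\lesssim\cA_\tau+\delta\epsilon|\{h>\tau\}|$. Since $\epsilon\le c_0\delta$, this and \eqref{eq:Nlower} imply \eqref{eq:stop}.
\end{proof}

\section{Proof of Proposition~\ref{prop:key}}\label{sec:proof}

\subsection{Choosing the approximations}
Mollifying $g$ would make the approximations depend on the behavior of $g$ away from $\Gamma_g$, which need not satisfy any square function estimate along $\Gamma_g$. We instead sample $g$ only on the manifolds already constructed.

Let $\Lambda\ge1$ be a constant depending only on $n$, to be fixed in the proof of Lemma~\ref{lem:compare}. We take $\epsilon$ small in terms of $\Lambda$. For $p\in\cN_j$, call an affine map $A\from\R^{2m}\to\R^{2n-2m}$ \emph{admissible} for $(j,p)$ if
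\[
\Lip A\le\Lambda\epsilon,\qquad|A(u(p))-g(p)|\le\Lambda\epsilon r_j.
\]
These maps form a nonempty compact set. For any choice of admissible maps $A_{j,p}$, let
\begin{equation}\label{eq:gj}
g_0=0,\qquad g_{j+1}=\sum_{p\in\cN_j}\chi_{j,p}\,(A_{j,p}\circ u).
\end{equation}
Since $|A_{j,p}\circ u-g|\lesssim\Lambda\epsilon r_j$ on $B_{2r_j}(p)$ and $\sum_p\nabla^l\chi_{j,p}=0$ for $l\ge1$,
\[
|g_j-g|\lesssim\Lambda\epsilon r_j,\qquad|\nabla^lg_j|\lesssim\Lambda\epsilon r_j^{1-l}\quad(l\ge1).
\]

We choose the $A_{j,p}$ recursively. Once $g_0,\dots,g_j$ are known, so is the map $F_{r_j}$ of Lemma~\ref{lem:gray}. Let $A_{j,p}$ minimize
\begin{equation}\label{eq:least}
\int_{F_{r_j}^{-1}(B_{5r_j}(p))}\big|(g-A\circ u)(F_{r_j}(\zeta))\big|^2\ud\zeta
\end{equation}
among admissible maps, with the choice $A_{j,p}=0$ when $g$ vanishes on $B_{5r_j}(p)$. Then every $g_j$ vanishes outside $B_8$. We obtain a $C\Lambda\epsilon$--deformation with $F_0(G)=\Gamma_g$. Let $h$ be its stopping scale for
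\[
\delta=\sqrt\epsilon.
\]

\subsection{Comparison with a Lipschitz map}
Fix $\tau\in(0,\frac12)$ and define
\[
\tilde F(\xi)=F_{h_\tau(\xi)}(\xi),\qquad\varphi=g\circ\tilde F,\qquad\psi=u\circ\tilde F-u.
\]
Let $s=h_\tau(\xi)$. Near $\xi$ we have $|M_s-I|\le2\delta$, and \eqref{eq:horizontal} gives $d(\tilde F(\zeta),F_s(\zeta))\le C\Lambda\epsilon\,d(\xi,\zeta)$. Since $G$ is geodesic, for small $\epsilon$ we get
\begin{equation}\label{eq:lip}
\Lip\tilde F\le2,\qquad\Lip\varphi\le2\epsilon,\qquad\Lip\psi\le3\delta.
\end{equation}
These bounds do not involve $\Lambda$. Both $\varphi$ and $\psi$ vanish outside $B_8$. The distance between $F_r$ and $\tilde F$ will be measured by
\[
e(\zeta,r)=\frac1r\int_0^{4r}(\one_{\Omega_\tau}a)(\zeta,s)\ud s+\one_{\{r<h(\zeta)\le65r\}}.
\]

\begin{lemma}\label{lem:compare}
If $\Lambda$ is large enough, then for $(\xi,r)\in\Omega_\tau$ with $r_{j+1}<r<r_j$ and $j\ge1$,
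\[
a(\xi,r)\lesssim\beta_\varphi(\xi,64r)+\epsilon\beta_\psi(\xi,64r)+\epsilon\|e(\cdot,r)\|_{B_{64r}(\xi)}.
\]
\end{lemma}

\begin{proof}
Denote the right side by $E$. Let $B=B_{64r}(\xi)$ and $x=F_r(\xi)$. Call $(i,p)$ \emph{relevant} if $i\in\{j-1,j\}$, $p\in\cN_i$, and $x\in B_{2r_i}(p)$. Note that $r<r_i<4r$. We have
\[
g_{j+1}-g_j=\sum_{p\in\cN_j}\sum_{q\in\cN_{j-1}}\chi_{j,p}\chi_{j-1,q}\,(A_{j,p}-A_{j-1,q})\circ u.
\]
By \eqref{eq:abound}, it suffices to find one affine map $A$ such that, for all relevant pairs,
\begin{equation}\label{eq:goal}
|(A-A_{i,p})(u(x))|+r\Lip(A-A_{i,p})\lesssim rE.
\end{equation}

We first construct $A$. Let $P_1\circ u$ and $P_2\circ u$ be the best affine approximations of $\varphi$ and $\psi$ in $L_2(B)$. By \eqref{eq:lip}, $\Lip P_1\lesssim\epsilon$ and $\Lip P_2\lesssim\delta$. Thus $A=P_1\circ(\id+P_2)^{-1}$ is well defined and $\Lip A\lesssim\epsilon$. Since
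\[
(g-A\circ u)\circ\tilde F=(\varphi-P_1\circ u)+\big(A(u+P_2\circ u)-A(u+\psi)\big),
\]
we have
\begin{equation}\label{eq:fit}
\|(g-A\circ u)\circ\tilde F\|_B\lesssim r\beta_\varphi(\xi,64r)+\epsilon r\beta_\psi(\xi,64r)\lesssim\epsilon r.
\end{equation}
The function $g-A\circ u$ is $C\epsilon$--Lipschitz on $\HH_n$, and for a relevant pair $\tilde F(B)\subset B_{140r}(p)$. Hence $|g(p)-A(u(p))|\lesssim\epsilon r$. None of these constants depends on $\Lambda$. We can therefore fix $\Lambda$ so that $A$ is admissible for every relevant pair.

Next, we transfer \eqref{eq:fit} to $F_{r_i}$. Let $\zeta\in B$, so that $h_\tau(\zeta)\le65r$. If $h_\tau(\zeta)\le r_i$, then \eqref{eq:horizontal} bounds $d(F_{r_i}(\zeta),\tilde F(\zeta))$ by $\int_0^{4r}(\one_{\Omega_\tau}a)(\zeta,s)\ud s$. Otherwise $\tau<r<h(\zeta)\le65r$, and this distance is at most $r$. In both cases it is at most $re(\zeta,r)$. Thus
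\begin{equation}\label{eq:fit2}
\|(g-A\circ u)\circ F_{r_i}\|_B\lesssim rE.
\end{equation}

Finally, we use minimality. We have $d(F_{r_i}(\xi),p)\le3r_i$. By \eqref{eq:straight}, every $\zeta\in G$ satisfies
\[
|d(F_{r_i}(\xi),F_{r_i}(\zeta))-d(\xi,\zeta)|\le\tfrac12\max\{d(\xi,\zeta),r_i\}.
\]
It follows that $B_r(\xi)\subset F_{r_i}^{-1}(B_{5r_i}(p))\subset B$. Since $A$ competes with $A_{i,p}$ in \eqref{eq:least}, the bound \eqref{eq:fit2} and the triangle inequality give
\[
\|(A-A_{i,p})\circ u\circ F_{r_i}\|_{B_r(\xi)}\lesssim rE.
\]
On $B_r(\xi)$ we have $h\le2r_i$, so \eqref{eq:M} and \eqref{eq:horizontal} give $|u(F_{r_i}(\zeta))-u(x)-u(\xi^{-1}\zeta)|\le3\delta r$. By \eqref{eq:norms}, the left side of \eqref{eq:goal} is then $\lesssim rE+\delta r\Lip(A-A_{i,p})$. The last term can be absorbed, which proves \eqref{eq:goal}.
\end{proof}

\subsection{Closing the estimate}
By Cauchy--Schwarz and Fubini's theorem,
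\[
\int_G\int_0^\infty e(\zeta,r)^2\,\frac{\mathrm dr}r\ud\zeta\lesssim\cA_\tau+|\{h>0\}|\lesssim\cA_\tau+1.
\]
The range $r\ge\frac12$ contributes $O(\epsilon^2)$ to $\cA_\tau$. On the remaining range we square and integrate the bound in Lemma~\ref{lem:compare}. By Theorem~\ref{thm:dor} and \eqref{eq:lip},
\[
\cA_\tau\lesssim\epsilon^2+\int_G|\nabla\varphi|^2+\epsilon^2\int_G|\nabla\psi|^2+\epsilon^2(\cA_\tau+1)\lesssim\epsilon^2+\epsilon^2\cA_\tau.
\]
Since $\tau>0$, the quantity $\cA_\tau$ is finite. Hence $\cA_\tau\lesssim\epsilon^2$, uniformly in $\tau$. Letting $\tau\to0$ in \eqref{eq:stop}, we get $|\{h>0\}|\lesssim\delta^{-2}\epsilon^2=\epsilon$. Take $F=F_0$. Then $d(F(\xi),\xi)\lesssim\epsilon$, and \eqref{eq:key} is \eqref{eq:straight} with $r=0$. This proves Proposition~\ref{prop:key}.\qed

\section{Proof of Theorem~\ref{thm:dini}}\label{sec:odd}

A hypersurface has a characteristic direction, corresponding to the factor $\R$ of its tangent group. As in \cite{CP,BV}, we parameterize it by following characteristic curves, and as in \cite{LDY,DFO}, we restrict to a fat Cantor set so as to be able to jump between curves.

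The exponent balances two losses. Suppose that the surface has flatness $b$ at scale $r$. Following the curves for time $\eta r/b$ creates distortion $\eta$, which by Proposition~\ref{prop:stop} costs measure $\eta^2$. Resetting the curves then requires a gap of length $\sqrt\eta\,r$, which costs measure $b/\sqrt\eta$. For $\eta=b^{2/5}$, both costs equal $b^{4/5}$.

\subsection{Reduction to hypersurfaces}
Fix $p\in S$ and a small $\epsilon>0$. After a translation, an automorphism, and an affine change of the target, we may assume that $p=0$, $w=0$, and that $\nabla f(0)$ is the projection $L$ onto the coordinates $(y_{m+1},x_{m+2},y_{m+2},\dots,y_n)$. For small $R$, let
\[
g=\chi\cdot(L\circ\pi-R^{-1}f\circ\dil_R),
\]
where $\chi$ is a fixed smooth cutoff, equal to $1$ on $B_{1/2}$ and supported in $B_1$. In $B_{1/2}$, the set $\dil_{1/R}S$ agrees with $\{L\circ\pi=g\}$. As $R\to0$, we have $\Lip g=o(1)$ and $\beta_g^\infty(r)\lesssim\beta_f^\infty(Rr)+o(1)r$ for $r\le4$. Put
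\[
b_j=\sup_{i\ge0}2^{-|i-j|/4}\beta_g^\infty(4r_i)+2^{-j/4}(\Lip g+R).
\]
Since $\beta^\infty_f(r)\le2\beta^\infty_f(s)$ for $r\le s\le2r$, condition \eqref{eq:dini} shows that for all small $R$,
\begin{equation}\label{eq:b}
2^{-1/4}\le b_{j+1}/b_j\le2^{1/4},\qquad\sum_jb_j\le\sum_jb_j^{4/5}\le\epsilon.
\end{equation}

Let $g_0=0$ and $g_j=\sum_{q\in\cN_j}\chi_{j,q}A_{j,q}$ for $j\ge1$, where $A_{j,q}$ is a best uniform affine approximation of $g$ on $B_{4r_j}(q)$. By \eqref{eq:norms}, neighboring approximations at the same or adjacent scales differ by $O(b_jr_j)$, and their gradients differ by $O(b_j)$. Hence
\begin{equation}\label{eq:smooth}
\begin{gathered}
|g_j-g|\lesssim b_jr_j,\qquad|\nabla g_j|\lesssim\epsilon,\qquad|\nabla(g_{j+1}-g_j)|\lesssim b_j,\\
|\nabla^lg_j|\lesssim b_jr_j^{1-l}\quad(l\ge2).
\end{gathered}
\end{equation}

Suppose that $k\ge3$, and write $g=(g',g'')\in\R\times\R^{k-1}$. Apply Lemma~\ref{lem:gray} to the maps $g_j''$, with $\HH_{m+1}$ in place of $G$. Then $a\lesssim b_j$ for $r_{j+1}<r<r_j$. By \eqref{eq:ode} and \eqref{eq:b}, $M_r$ converges uniformly as $r\to0$, and $|M_r-I|\lesssim\epsilon$. For a fixed small $\delta$ there are no bad pairs, so by \eqref{eq:straight}, $F_0\from\HH_{m+1}\to\Gamma_{g''}$ is bilipschitz. Moreover, \eqref{eq:M} and \eqref{eq:horizontal} give $|\nabla M_{r_j}|\lesssim b_j/r_j$ and $d(F_{r_j},F_0)\lesssim b_jr_j$. Thus $\beta^\infty_{\pi\circ F_0}(r_j)\lesssim b_j$.

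It follows that $\hat f=(y_{m+1}-g')\circ F_0$ is a $C^1_{\mathrm H}$ function on $\HH_{m+1}$ with nonvanishing gradient and $\beta^\infty_{\hat f}(r_j)\lesssim b_j$. The map $F_0$ takes $\hat f^{-1}(0)$ onto $\{L\circ\pi=g\}$. So it suffices to treat $k=1$.

From now on $n=m+1$. We will show that $\{y_n=g\}\cap B_{1/2}$ contains the image of a Borel subset of $\R\times G$ of measure $\gtrsim1$ under a map with bilipschitz constant $\lesssim1$. This proves the theorem. Indeed, by exhaustion, $S$ is the union of a bilipschitz rectifiable set and a Borel set $S'$ that meets every bilipschitz image in a null set. The claim, applied for all $p$ and all small $R$, shows that $S'$ has no density points in $S$. Since $S$ is locally Ahlfors regular, $S'$ is null.

\subsection{Characteristic flows}
Let $X^t$ and $Y^y$ be the one-parameter subgroups in the directions $x_n$ and $y_n$. They commute with $G$. In the coordinates $X^t\xi Y^y$, with $\xi\in G$, we have $\theta=\theta_G+y\ud t$, and
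\begin{equation}\label{eq:slice}
d(X^t\xi Y^y,X^t\zeta Y^{y'})\approx d(\xi,\zeta)+|y-y'|.
\end{equation}
By the contraction principle, the sets $\{y_n=g\}$ and $\{y_n=g_j\}$ are graphs $\{y=\phi(t,\xi)\}$ and $\{y=\phi_j(t,\xi)\}$. These functions vanish outside a fixed bounded set, and $\phi_0=0$. In what follows, their derivatives are taken in $\xi$. For $e\in\R^{2m}$, the derivative $X_e\phi_j$ is the value of $X_eg_j/(1-\partial_yg_j)$ on the graph, where $\partial_y$ is a left-invariant horizontal field. Let $\psi_j=\phi_{j+1}-\phi_j$. From \eqref{eq:smooth} we obtain
\begin{equation}\label{eq:phi}
\begin{gathered}
|\phi_j-\phi|\lesssim b_jr_j,\qquad|\nabla\phi_j|\lesssim\epsilon,\\
|\nabla^l\phi_j|\lesssim b_jr_j^{1-l}\quad(l\ge2),\qquad|\nabla^l\psi_j|\lesssim b_jr_j^{1-l}\quad(l\ge0).
\end{gathered}
\end{equation}

Recall that the vector fields on $G$ that generate contact flows are exactly the fields $\cX_H=HZ+X_{J\nabla H}$, where $H$ is a function and $J\nabla H$ is defined by $\omega(J\nabla H,e)=X_eH$; see \cite{KR}. For $\lambda\in[0,1]$, let $\Phi^{j,\lambda}_{s\to t}$ be the flow from time $s$ to time $t$ of the time-dependent field $-\cX_{\phi_j+\lambda\psi_j}$. If $\xi(t)$ is a trajectory of $\Phi^{j,0}$, then
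\begin{equation}\label{eq:char}
t\longmapsto X^t\xi(t)Y^{\phi_j(t,\xi(t))}
\end{equation}
is horizontal. Its speed is at most $2$, because $|\nabla\phi_j|\lesssim\epsilon$ and it lies in $\{y_n=g_j\}$ with $|\nabla g_j|\lesssim\epsilon$. Put
\[
T_j=b_j^{-3/5}r_j,\qquad\ell_j=b_j^{1/5}r_j.
\]
By \eqref{eq:b}, both sequences decrease geometrically.

\begin{lemma}\label{lem:H}
If $0\le t-t_*\le T_j$, then $\partial_\lambda\Phi^{j,\lambda}_{t_*\to t}=\cX_H\circ\Phi^{j,\lambda}_{t_*\to t}$, where $H$ vanishes outside a fixed bounded set and
\[
|\nabla^lH|\lesssim b_j^{2/5}r_j^{2-l}\qquad(l\ge0).
\]
\end{lemma}
\begin{proof}
We omit $j,\lambda$ from the notation for the flow. For $s\in[t_*,t]$, let $N_s=\nabla(u\circ\Phi_{t\to s})$. Then $N_t=\id$ and
\[
\partial_sN_s=-\big(\nabla J\nabla(\phi_j+\lambda\psi_j)\circ\Phi_{t\to s}\big)N_s.
\]
By \eqref{eq:phi}, $T_j|\nabla^{l+2}(\phi_j+\lambda\psi_j)|\lesssim b_j^{2/5}r_j^{-l}$. Gronwall's inequality gives $|N_s-\id|\lesssim b_j^{2/5}$. Differentiating the equation by means of \eqref{eq:chain}, we get $|\nabla^lN_s|\lesssim r_j^{-l}$ by induction on $l$.

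Write $\Phi_{t\to s}^*\theta_G=c_s\theta_G$. Then $N_s^*\omega=c_s\omega$, so $c_s\approx1$ and $|\nabla^lc_s|\lesssim r_j^{-l}$. By variation of constants, the derivative in $\lambda$ is given by the field $-\int_{t_*}^t(\Phi_{s\to t})_*\cX_{\psi_j(s,\cdot)}\ud s$. This is a contact field, and applying $\theta_G$ shows that it is $\cX_H$ with
\[
H=-\int_{t_*}^tc_s^{-1}\,\psi_j(s,\Phi_{t\to s}(\cdot))\ud s.
\]
Hence $|\nabla^lH|\lesssim T_jb_jr_j^{1-l}=b_j^{2/5}r_j^{2-l}$.
\end{proof}

\subsection{The parameterization}
Let $C_{-1}=[0,\frac1{10}]$ and
\[
C_j=C_{j-1}\setminus\bigcup_{i\ge1}(iT_j-\ell_j,iT_j),\qquad C_\infty=\bigcap_jC_j.
\]
The components of $C_j$ have length at most $T_j$ and are at least $\ell_j$ apart. Step $j$ removes at most a fraction $2\ell_j/T_j=2b_j^{4/5}$ of $C_{-1}$, so $|C_\infty|\ge\frac1{20}$. For $t\in C_j$, let $t_j$ be the left endpoint of its component in $C_j$.

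Set $F^t_1=\id_G$ for $t\in C_{-1}$. For $t\in C_j$, define recursively
\[
F^t_r=\Phi^{j,\lambda}_{t_j\to t}\circ F^{t_j}_{r_j},\qquad r=r_j-\lambda r_{j+1},\quad0\le\lambda\le1.
\]
Since $\phi_0=0$ and $\Phi^{j-1,1}=\Phi^{j,0}$, the curve $t\mapsto F^t_{r_j}(\xi)$ is a trajectory of $\Phi^{j,0}$ on each component of $C_{j-1}$. In particular, the definition is consistent at $\lambda=0$.

Fix $t\in C_\infty$. By Lemma~\ref{lem:H}, the family $F^t_r\from G\to G$ has $v_r=-r_{j+1}^{-1}J\nabla H$ and $a\lesssim b_j^{2/5}$ for $r_{j+1}<r<r_j$. As $\lambda$ runs through $[0,1]$, each point moves with horizontal velocity $O(b_j^{2/5}r_j)$ and vertical velocity $O(\ell_j^2)$, hence by a distance $O(\ell_j)$. Summing over scales,
\begin{equation}\label{eq:move}
d(F^t_r(\xi),F^t_s(\xi))\lesssim\ell_j\qquad(0\le s\le r\le r_j).
\end{equation}
Thus $F^t_r$ is a $C\epsilon^{1/4}$--deformation. We apply Proposition~\ref{prop:stop} with a fixed small $\delta$, and call the stopping scale $h^t$. By \eqref{eq:stop} and \eqref{eq:straight},
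\begin{equation}\label{eq:good}
\begin{gathered}
|\{h^t>0\}|\lesssim\sum_jb_j^{4/5}\le\epsilon,\\
d(F_0^t(\xi),F_0^t(\zeta))\approx d(\xi,\zeta)\quad\text{for all $\zeta\in G$, if }h^t(\xi)=0.
\end{gathered}
\end{equation}
Let $E=\{(t,\xi)\in C_\infty\times B_{1/10}:h^t(\xi)=0\}$. The condition $h^t(\xi)>0$ defines a projection of a $\sigma$--compact set, so $E$ is Borel. For small $\epsilon$, we have $|E|\gtrsim1$. Define
\[
\Psi(t,\xi)=X^tF_0^t(\xi)Y^{\phi(t,F_0^t(\xi))},\qquad
\Psi_j(t,\xi)=X^tF_{r_j}^t(\xi)Y^{\phi_j(t,F_{r_j}^t(\xi))}.
\]
Then $\Psi(E)\subset\{y_n=g\}\cap B_{1/2}$. By \eqref{eq:slice}, \eqref{eq:phi}, and \eqref{eq:move}, $d(\Psi,\Psi_j)\lesssim\ell_j$ on $C_\infty\times G$.

Let $t\ne t'$ be points of $C_\infty$, and let $j$ be the first index for which they lie in different components of $C_j$. Then $|t-t'|\ge\ell_j$. Between $t$ and $t'$, the curve $\Psi_j(\cdot,\zeta)$ has the form \eqref{eq:char}. Therefore
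\[
d(\Psi(t,\zeta),\Psi(t',\zeta))\lesssim|t-t'|\qquad\text{for every }\zeta\in G.
\]
If $(t,\xi)\in E$, then $d(\Psi(t,\xi),\Psi(t,\zeta))\approx d(\xi,\zeta)$ by \eqref{eq:slice} and \eqref{eq:good}. Comparing $x_n$--coordinates also gives $d(\Psi(t,\xi),\Psi(t',\zeta))\ge|t-t'|$. These three bounds and the triangle inequality yield
\[
d(\Psi(t,\xi),\Psi(t',\zeta))\approx|t-t'|+d(\xi,\zeta)\qquad\text{on }E.
\]
This proves the claim, and with it Theorem~\ref{thm:dini}.\qed

\appendix
\section{Sharpness of the exponent}\label{app}

In this appendix, $\pi$ denotes the number. Fix $1<\alpha\le\frac54$ and let
\[
b_j=j^{-\alpha},\qquad\rho_j=10^{-j},\qquad\phi(s)=\sum_{j\ge1}b_j\rho_j\sin(s/\rho_j).
\]
Then $\phi$ is $C^1$. On any interval of length $2r\le2$, it differs from an affine function by at most
\begin{equation}\label{eq:zyg}
C\sum_jb_j\min\{\rho_j,r^2/\rho_j\}\lesssim r(\log\tfrac2r)^{-\alpha}.
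\end{equation}
The same bound holds for $\alpha>\frac54$, with a constant depending on $\alpha$; in that case Theorem~\ref{thm:dini} applies to the example in the introduction. We will deduce Theorem~\ref{thm:sharp} from the following lemma.

\begin{lemma}\label{lem:nosol}
If $w\in C^{1,1}(\R^2)$, then $\{(t,s):\partial_tw(t,s)=\phi(s)\}$ has measure zero.
\end{lemma}

\begin{proof}
Suppose not. After a translation in $t$ and a cutoff, $w$ has compact support and the equation holds on a compact set $K\subset(0,1)\times\R$ of positive measure. Constants in this proof may depend on $w$ and $K$. Let $K_s=\{t:(t,s)\in K\}$.

Let $\Delta_j$ be the forward difference in $s$ with step $\pi\rho_j$. It annihilates the terms of $\phi$ with index $i>j$. Since $b_i\le3^{j-i}b_j$ for $i<j$,
\[
|\Delta_j^3\phi(s)+8b_j\rho_j\sin(s/\rho_j)|\le\pi^3\rho_j\sum_{i<j}b_i100^{i-j}\le b_j\rho_j.
\]
So $\Delta_j^3\phi\ge b_j\rho_j$ on $P_j=\{s:\sin(s/\rho_j)\le-\frac12\}$. Write $s_i=s+i\pi\rho_j$ for $i=0,1,2,3$, and let
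\[
K^j=\{(t,s):s\in P_j\text{ and }t\in K_{s_i}\text{ for }i=0,1,2,3\}.
\]
By the continuity of translations in $L_1$ and the periodicity of $P_j$, we have $|K^j|\to|K|/3$.

Put $q_j=\rho_j^{-2}\Delta_j^3w$, $\eta_j=b_j^{2/5}$, and $\ell_j=b_j^{1/5}\rho_j$. At frequency $\lambda$ in $s$, the multiplier of $\rho_j^{-2}\Delta_j^3$ is $\lesssim\lambda^2\min\{\rho_j|\lambda|,(\rho_j|\lambda|)^{-2}\}$. Plancherel's theorem gives
\begin{equation}\label{eq:large}
\sum_jb_j^{4/5}\,|\{|q_j|\ge\eta_j\}|\le\sum_j\|q_j\|_2^2\lesssim\|\partial_s^2w\|_2^2<\infty.
\end{equation}

We now bound the part of $K^j$ where $|q_j|<\eta_j$. Call the components of $(0,1)\setminus K_s$ the \emph{gaps} of $K_s$, and let
\[
\sigma_j(s)=\sum_{\text{gaps $U$ of }K_s}\min\{\ell_j,|U|^2/\ell_j\}.
\]
Since $\ell_j$ decreases geometrically, $\sum_j\sigma_j(s)\lesssim\sum_U|U|\le1$.

Fix $j$ and $s\in P_j$. Remove from $(0,1)$ all gaps of $K_{s_0},\dots,K_{s_3}$ of length at least $\ell_j$. If there are $N$ such gaps, what remains is a union of at most $N+1$ intervals, and it contains the slice of $K^j$ at $s$. The function $\partial_tw(\cdot,s_i)-\phi(s_i)$ is Lipschitz and vanishes on $K_{s_i}$, so it is $O(|U|)$ on each shorter gap $U$ of $K_{s_i}$. On the remaining intervals we therefore have
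\[
\partial_tq_j\ge\frac{b_j}{\rho_j}-\frac C{\rho_j^2}\sum_{|U|<\ell_j}|U|\one_U,
\]
where the sum runs over the gaps of all four sets. The truncation of $q_j$ at $\pm\eta_j$ has derivative $\one_{\{|q_j|<\eta_j\}}\partial_tq_j$ almost everywhere, and it increases by at most $2\eta_j$ across each interval. Hence
\[
\frac{b_j}{\rho_j}\,|\{t:(t,s)\in K^j,\ |q_j|<\eta_j\}|\le2\eta_j(N+1)+\frac C{\rho_j^2}\sum_{|U|<\ell_j}|U|^2.
\]
Multiplying by $\rho_jb_j^{-1/5}$, we get
\[
b_j^{4/5}\,|\{t:(t,s)\in K^j,\ |q_j|<\eta_j\}|\lesssim\ell_j+\sum_{i=0}^3\sigma_j(s_i).
\]
Integrate in $s$ over a bounded interval containing the projection of $K$, sum over $j$, and add \eqref{eq:large}. This gives $\sum_jb_j^{4/5}|K^j|<\infty$. But $|K^j|\to|K|/3>0$ and $\sum_jj^{-4\alpha/5}=\infty$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
Let $N=m+l$ and
\[
f=\big(y_{m+1}-\phi(x_1),\ y_{m+2},\dots,y_N,\ x_{N+1},y_{N+1},\dots,x_n,y_n\big).
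\]
For $\alpha=\frac54$, \eqref{eq:zyg} gives the bound on $\beta_f^\infty$; the rest of the proof works for all $1<\alpha\le\frac54$. The fibers of $f$ are regular and are left translates of $S=f^{-1}(0)\subset\HH_N$. On $\ker\nabla f$,
\[
\omega=\mathrm dx_1\wedge(\mathrm dy_1-\phi'(x_1)\ud x_{m+1})+\sum_{i=2}^m\mathrm dx_i\wedge\mathrm dy_i
\]
has rank $2m$, so every tangent group is isomorphic to $\WW$.

Suppose that a Lipschitz map $F$ from a subset of $\WW$ to $S$ has image of positive measure. Then one of the compact sets $K$ in Theorem~\ref{thm:pansu} has positive measure. Let $\xi_0\in K$ be a density point. Since $f\circ F=0$, the differential $DF_{\xi_0}$ is an isomorphism onto $T_{F(\xi_0)}S$. With $c=\phi'(x_1(F(\xi_0)))$, this group contains the horizontal subspace
\[
\{y_1=cx_{m+1},\ y_{m+1}=cx_1,\ y_i=0\text{ for all other }i\}\subset\R^{2N},
\]
which is Lagrangian and is a graph over $x=(x_1,\dots,x_N)$. Its preimage under $DF_{\xi_0}$ is a horizontal subgroup $V\cong\R^N$ of $\WW$.

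Replace $K$ by its intersection with a small closed ball around $\xi_0$. By Fubini's theorem, some coset $\xi V$ meets $K$ in a set of positive $N$--dimensional measure. By uniform differentiability and the continuity of $DF$, the map $x\circ F$ is bilipschitz on this set. We thus obtain a compact set $K'\subset\R^N$ of positive measure and a Lipschitz map
\[
K'\ni x\longmapsto p(x)=(x,y(x),z(x))\in S.
\]
Let $w(x)=\frac12x\cdot y(x)-z(x)$. The group law gives
\begin{align*}
w(x')-w(x)&=\tfrac12(y(x)+y(x'))\cdot(x'-x)-z\big(p(x)^{-1}p(x')\big)\\
&=y(x)\cdot(x'-x)+O(|x'-x|^2),
\end{align*}
and $y$ is Lipschitz. By Whitney's theorem \cite[Chapter VI, Theorem 4]{Stein}, $w$ extends to a $C^{1,1}$ function on $\R^N$ whose gradient is $y$ on $K'$. In particular, $\partial_{m+1}w=\phi(x_1)$ on $K'$. Some plane parallel to the $x_{m+1}$ and $x_1$ axes meets $K'$ in a set of positive area, and restricting $w$ to it contradicts Lemma~\ref{lem:nosol}.
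\end{proof}

\end{document}
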